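\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DTIME}{\mathsf{DTIME}}

\title{The Approximation Threshold of Unique-Machine\\ Precedence Scheduling for Unit-Length Jobs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Unique-Machine Precedence Scheduling (UMPS), jobs with arbitrary precedence constraints must run on prescribed machines, and the makespan is to be minimized. Guruswami, Ren and Tang (2026) showed that for $N$ unit-length jobs, every constant factor is NP-hard, and a factor $(\log N)^\gamma$ is quasi-NP-hard for some small $\gamma>0$.

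We show that the right exponent for quasi-polynomial-time algorithms is $2$. Unit-length UMPS is quasi-NP-hard to approximate within $(\log N)^{2-\varepsilon}$ for every $\varepsilon>0$, even for series-parallel orders. Conversely, a randomized $N^{O(\log N)}$-time algorithm achieves the factor $O(\log^2N\,(\log\log N)^5)$ on all instances. In particular, the $N^\varepsilon$-hardness conjectured by Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang (2022) is false unless NP has randomized quasi-polynomial-time algorithms. We also raise the NP-hardness factor from a constant to $(\log N)^{1-\varepsilon}$.

The lower bounds come from a recursive instance in which the load of a machine behaves like a critical branching process. The algorithm combines reweighted means of a Sherali--Adams solution through a random formula of minima and maxima.
\end{abstract}

\tableofcontents

\section{Introduction}

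A schedule for precedence-constrained jobs usually makes two kinds of decisions: where each job runs, and when. \emph{Unique-Machine Precedence Scheduling} (UMPS) isolates the second kind by fixing the machine of every job in the input. It contains job shop scheduling, and it reduces to scheduling with non-uniform communication delays \cite{DKR,RSY}. Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang, who introduced the problem, expected it to be very hard. Throughout, $N$ is the number of jobs.

\begin{conjecture}[{\cite[Conjecture 2]{DKR}}]\label{conj}
For some constant $\varepsilon>0$, approximating unit-length UMPS within $N^\varepsilon$ is NP-hard.
\end{conjecture}

For unit lengths, the best lower bound was long the factor $5/4$ for job shops \cite{WHH}. Guruswami, Ren and Tang \cite{GRT} recently proved NP-hardness for every constant factor. They also proved hardness of $(\log N)^\gamma$ for an unspecified small $\gamma>0$, assuming $\NP\not\subseteq\DTIME(n^{\operatorname{polylog}n})$. To our knowledge these are the strongest published bounds.

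We show that $\gamma$ can be any constant below $2$, and that this is optimal for quasi-polynomial-time algorithms.

\begin{theorem}\label{thm:hard}
Unless $\NP\subseteq\DTIME(n^{\operatorname{polylog}n})$, unit-length UMPS has no quasi-polynomial-time $(\log N)^{2-\varepsilon}$-approximation for any $\varepsilon>0$. Unless $\NP\subseteq\bigcap_{\eta>0}\DTIME(2^{n^\eta})$, it has no quasi-polynomial-time $o(\log^2N/(\log\log N)^3)$-approximation.
\end{theorem}

\begin{theorem}\label{thm:alg}
Unit-length UMPS has a randomized $O(\log^2N\,(\log\log N)^5)$-approximation with expected running time $N^{O(\log N)}$.
\end{theorem}

So if NP has no randomized quasi-polynomial-time algorithms, the best ratio achievable in that time is $(\log N)^{2\pm o(1)}$, and Conjecture~\ref{conj} fails. We also strengthen the NP-hardness result.

\begin{theorem}\label{thm:np}
For every $\varepsilon>0$, approximating unit-length UMPS within $(\log N)^{1-\varepsilon}$ is NP-hard.
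\end{theorem}

Both lower bounds hold for series-parallel precedence orders. We do not know whether the ratio in Theorem~\ref{thm:alg} is attainable in polynomial time, or whether the exponent in Theorem~\ref{thm:np} can exceed $1$.

Several ingredients come from earlier work. From \cite{GRT} we take the idea of encoding colors as time offsets, with cyclic shifts filling the slots and long chains paying for the offsets. Recursive constructions give nearly log-squared hardness for group Steiner tree \cite{HK} and, closest to our setting, for shortest paths with vector costs \cite{CMM}. Sandeep \cite{San} proved nearly logarithmic hardness for vector scheduling under a quasi-polynomial assumption. Our shift-invariant encoding of Label Cover follows an idea of Khanna, Linial and Safra \cite{KLS}.

On the algorithmic side, Levey and Rothvoss \cite{LR} applied Sherali--Adams conditioning to precedence scheduling. Local density and random maps to the line come from Feige's bandwidth algorithm \cite{Fei}. We also use clustering with exponential radii and shifts \cite{Bar,MPX}, telescoping of volume growth across scales \cite{KLMN}, and H\"older's inequality for families with limited dependence \cite{Fin}.

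\subsection{Proof overview}

We start with one level of the reduction. Take a hypergraph of triples that, in the yes case, has a $3$-coloring in which every triple sees all three colors. Give each vertex a long chain of steps. For each triple and each residue modulo $3$, one machine serves the steps with that residue in the three chains. Delaying each chain according to its color gives every machine at most one job at a time. In the no case, the positions of the chains at any instant still define a coloring. A random machine then has load $1$ on average, but load $0$ with constant probability.

Now replace every step by a copy of the whole construction, to depth $h$. The load of a random machine at a fixed instant evolves like a critical branching process. A population of size $\ell$ fluctuates by about $\sqrt\ell$ in one generation. Three-wise independence suffices to realize this gain, so polynomially many choices per level are enough. After $h$ levels some machine has load $\Omega(h^2)$, while $\log N$ is only $O(h\log(nh))$.

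The algorithm looks for a function $f$ on the jobs that increases along precedences and puts few jobs of each machine in each unit interval. The mean of a Sherali--Adams solution has the first property. To get the second, we cut the jobs into clusters at each of $O(\log N)$ scales and shift the clusters independently. Adding such perturbations would use up some of the slack in the precedence constraints at every scale. Instead, we join adjacent clusters using the means of \emph{reweighted} solutions, combined by minima and maxima. These operations preserve the precedence constraints exactly, and each reweighted solution can be rounded further. What remains is essentially one logarithm for the scales and one for a union bound.

Section~\ref{sec:pre} has the definitions. Section~\ref{sec:red} gives the reduction, Section~\ref{sec:amp} proves the two amplification theorems it needs, and Section~\ref{sec:alg} gives the algorithm.

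\section{Preliminaries}\label{sec:pre}

\begin{definition}[Unit-length UMPS]
An instance is a set $J$ of $N$ unit-length jobs, a partial order $\prec$ on $J$, and a partition of $J$ into machines. A schedule assigns nonnegative start times so that jobs of one machine do not overlap and $x$ finishes before $y$ starts whenever $x\prec y$. The minimum makespan is $\OPT$.
\end{definition}

Rounding start times down preserves feasibility, so some optimal schedule is integral.

\begin{definition}[Phase systems]
A \emph{phase system} consists of a finite set $V$ with a probability distribution $\pi$, an integer $k\ge2$, and a list $\cE$ of subsets of $V\times\Z_k$, called \emph{tests}. For $\chi:V\to\Z_k$ and a test $E$, let $E[\chi]=\{v:(v,\chi(v))\in E\}$. The system is \emph{solvable} if some $\chi$ satisfies $|E[\chi+s]|\le1$ for all $E\in\cE$ and $s\in\Z_k$.
\end{definition}

\begin{definition}[Rules and snapshots]
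Fix a depth $h$. An \emph{address} is a word of length at most $h$ over $V\times\Z_k$. A \emph{rule} maps each address of length less than $h$ to a test or to $\emptyset$. A sequence of rules $(R_1,\dots,R_j)$ \emph{accepts} the address $a_1\cdots a_j$ if $a_i\in R_i(a_1\cdots a_{i-1})$ for all $i$.

A \emph{snapshot} is a set $A\subseteq V^h$ together with a map $\chi_w:V\to\Z_k$ for each word $w$ over $V$ of length less than $h$. It gives the word $v_1\cdots v_j$ the address whose $i$th letter is $(v_i,\chi_{v_1\cdots v_{i-1}}(v_i))$. Its \emph{density} is $\pi^h(A)$. The \emph{load} of $(R_1,\dots,R_h)$ is the number of words of $A$ whose addresses it accepts.
\end{definition}

We encode the addresses of each length as distinct integers in $[0,2^b)$, where $b=h\lceil\log_2(k|V|)\rceil$.

\begin{lemma}\label{lem:mod}
Any set of at most $m$ addresses of one length has distinct residues modulo some $r\le bm^2+1$.
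\end{lemma}
\begin{proof}
The product of the absolute pairwise differences is positive and less than $2^{bm^2}$. Since $\operatorname{lcm}(1,\dots,t)\ge2^{t-1}$ \cite{Far}, some $r\le bm^2+1$ does not divide it.
\end{proof}

\section{A Reduction from Phase Systems to Unit-Length UMPS}\label{sec:red}

\begin{theorem}\label{thm:red}
Given a phase system, a depth $h$ and a family $\cR$ of efficiently computable rules, put $L=(kh)^h$. One can construct a series-parallel unit-length UMPS instance with $L\le N\le2(kh|V||\cR|)^h$, in time polynomial in this upper bound, such that:
\begin{itemize}
\item If the system is solvable, then $\OPT\le3L$.
\item If $\OPT=\alpha L$ and $\bar\alpha=8\alpha\log_2(4\alpha)$, then there is a snapshot of density $\varphi\ge1/\bar\alpha$ in which every sequence in $\cR^h$ has load at most $\bar\alpha\varphi$.
\end{itemize}
\end{theorem}

\subsection{Construction}

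\paragraph{Blocks.} Let $K=kh$. A \emph{block} of depth $j\le h$ is a sequence $(v_1,t_1)\cdots(v_j,t_j)$ with $v_i\in V$ and $0\le t_i<K$. Its \emph{word} is $v_1\cdots v_j$, and its \emph{address} is obtained by reducing each $t_i$ modulo $k$. Blocks of depth $h$ are \emph{leaves}. The jobs of any other block are those of its sub-blocks, which are obtained by appending a pair $(v,t)$. For each $v$, all jobs of sub-block $(v,t)$ precede all jobs of sub-block $(v,t+1)$.

\paragraph{Machines.} There is one machine for each sequence in $\cR^h$. A leaf has one job on every machine that accepts its address, and one more job on a private machine. The jobs within a leaf are incomparable.

The order is series-parallel and the size bounds are immediate. Blocks with the same word are totally ordered. Each word in $V^h$ has $L$ leaves, so $\alpha\ge1$.

\subsection{Completeness}

\begin{lemma}[Completeness]
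If the system is solvable, then $\OPT\le(K+k-1)^h\le3L$.
\end{lemma}
\begin{proof}
Let $\chi$ be a solution, and let $o(v)\in\{0,\dots,k-1\}$ be congruent to $-\chi(v)$. Give each block of depth $j$ an interval of length $(K+k-1)^{h-j}$, as follows. Divide the interval of a block into $K+k-1$ equal slots numbered from $0$, and place sub-block $(v,t)$ in slot $t+o(v)$. All jobs of a leaf run in its unit interval. The precedences hold.

Suppose that one machine accepts two leaves placed at the same time. Where they first differ, they use sub-blocks $(v,t)\ne(v',t')$ in the same slot $s$ of the same block. Then $v\ne v'$, $t\equiv\chi(v)+s$ and $t'\equiv\chi(v')+s$ modulo $k$. The test $E$ that the machine assigns to this block has $v,v'\in E[\chi+s]$, a contradiction.
\end{proof}

\subsection{Soundness}

\begin{lemma}[Soundness]
A schedule of makespan $\alpha L$ yields a snapshot as in Theorem~\ref{thm:red}.
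\end{lemma}
\begin{proof}
The \emph{span} of a block is the half-open interval from its first start time to its last completion time. The $L$ leaves with a given word have disjoint spans, so at least half of these spans have length in $[1,2\alpha]$.

Group the lengths into at most $\log_2(4\alpha)$ classes $[\ell,2\ell)$, with $\ell$ a power of two. For some class, a word drawn from $\pi^h$ has at least $L/(2\log_2(4\alpha))$ leaves of that class in expectation. For a time $\tau$, let $A$ be the set of words having a leaf of that class whose span contains $\tau$. Averaging over $\tau\in[0,\alpha L)$, we can fix $\tau$ with
\[
\varphi:=\pi^h(A)\ge\frac{\ell}{2\alpha\log_2(4\alpha)}=\frac{4\ell}{\bar\alpha}.
\]
For each word $wv$, at most one block with that word has $\tau$ in its span. If this block exists and ends in $(v,t)$, set $\chi_w(v)=t\bmod k$; otherwise set $\chi_w(v)=0$. Each word in $A$ then receives the address of its leaf. A machine of load $m$ runs $m$ jobs inside $(\tau-2\ell,\tau+2\ell)$, so $m\le4\ell\le\bar\alpha\varphi$.
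\end{proof}

\subsection{Unit-Length UMPS Hardness}

The next two theorems are proved in Section~\ref{sec:amp}. Each maps a 3SAT formula of size $n$ to a phase system and a family of rules, and the system is solvable whenever the formula is satisfiable.

\begin{theorem}[Quadratic amplification]\label{thm:quad}
For every $h\ge2$ there is such a reduction, with $k=3$ and with running time and output size $\operatorname{poly}(n,h)$, having the following property. If the formula is unsatisfiable, then in every snapshot of density $\varphi>0$ some sequence in $\cR^h$ has load $\Omega(h^2\varphi)$.
\end{theorem}

\begin{theorem}[Constant-depth amplification]\label{thm:const}
There is an absolute constant $C$ such that for each fixed $h\ge2$, with $B=\lfloor(\log n)^{1/(h+C)}\rfloor$, there is such a reduction, with $k$, running time and output size $\operatorname{poly}(n)$, having the following property. If the formula is unsatisfiable, then in every snapshot of density $\varphi\ge B^{-h}$ some sequence in $\cR^h$ has load at least $B^h\varphi/O(\log B)^h$.
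\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Theorems~\ref{thm:red} and~\ref{thm:quad}, a no instance has $\bar\alpha=\Omega(h^2)$. The gap is therefore $\Omega(h^2/\log h)$, and $h\le\log_2N=O(h\log(nh))$.

Take $h=\lceil(\log n)^D\rceil$ for a constant $D$. The reduction is quasi-polynomial and $\log N=O(h^{1+1/D})$. The gap exceeds $(\log N)^{2-\varepsilon}$ once $(1+1/D)(2-\varepsilon)<2$.

For the second claim take $h=\lceil n^\eta\rceil$. Then $\log N=O_\eta(h\log h)$, so the gap is $\Omega_\eta(\log^2N/(\log\log N)^3)$. A quasi-polynomial-time algorithm with an asymptotically smaller ratio would decide 3SAT in time $2^{n^{O(\eta)}}$ for every $\eta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Use Theorem~\ref{thm:const}, so that $N=\operatorname{poly}(n)$. In a no instance, either $\bar\alpha>B^h$, or the snapshot has density at least $B^{-h}$ and hence $\bar\alpha\ge B^h/O(\log B)^h$. In both cases the gap exceeds $B^{h-1}$ for large $n$. Choose $h$ with $(h-1)/(h+C)>1-\varepsilon$.
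\end{proof}

\section{Load Amplification}\label{sec:amp}

\subsection{Proof of Theorem~\ref{thm:quad}}

\begin{lemma}\label{lem:dev}
Let $X_1,\dots,X_m\ge0$ be three-wise independent variables on a finite probability space, with means $\mu_i>0$ and $\Pr[X_i=0]\ge\delta$. Then some outcome has $\sum_iX_i\ge\sum_i\mu_i+\delta\sigma/2$, where $\sigma^2=\sum_i\mu_i^2$.
\end{lemma}
\begin{proof}
Put $\delta_i=\Pr[X_i=0]$ and $\psi_i=\delta_i-\one[X_i=0]$. Let $S=\sum_i\mu_i\psi_i/\sigma$ and $Y=\sum_i(X_i-\mu_i)$. We have
\[
\E\psi_i=0,\qquad \E\psi_i^2\le\delta_i,\qquad \E[(X_i-\mu_i)\psi_i]=\delta_i\mu_i,\qquad \E[(X_i-\mu_i)\psi_i^2]\ge-\delta_i\mu_i.
\]
Three-wise independence removes all cross terms. Using $\mu_i\le\sigma$, we get
\[
\E[Y(1+S)^2]\ge\sum_i\delta_i\mu_i^2\Big(\frac2\sigma-\frac{\mu_i}{\sigma^2}\Big)\ge\delta\sigma,\qquad \E(1+S)^2\le2.
\]
Hence $\max Y\ge\delta\sigma/2$.
\end{proof}

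\paragraph{The tests.} We use gap $3$-coloring \cite{Pet}. For some constant $\delta_0>0$, 3SAT reduces in polynomial time to a graph $G$ that is $3$-colorable in the yes case. In the no case, every $3$-coloring leaves at least a $\delta_0$ fraction of the edges monochromatic.

Let $V=V(G)\cup E(G)$, and associate with each edge $e=uv$ the triple $\{u,v,e\}$. Let $q$ be the least power of $3$ with $q\ge\max\{3|E(G)|,\,bh^6+1\}$. List $q/3$ triples by cycling through the edges. For each listed triple $\Delta$ and each $s\in\Z_3$, include the test $\Delta\times\{s\}$. Let $\pi$ be the law of a uniform element of a uniform listed triple.

A proper coloring of $G$, extended by giving each edge the color missing from its endpoints, solves the system. In the no case, fix any $\chi$. At least a $\delta_0/2$ fraction of the listed triples miss a color. So with $\delta=\delta_0/6$, a uniform test $E$ satisfies
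\begin{equation}\label{eq:test}
\Pr[v\in E[\chi]]=\pi(v)\quad\text{for all }v,\qquad\Pr[E[\chi]=\emptyset]\ge\delta.
\end{equation}

\paragraph{The rules.} Identify both the list of tests and $\{0,\dots,q-1\}$ with $\F_q$. A rule is given by a modulus $r\le bh^6+1$ and a polynomial $P$ over $\F_q$ of degree at most $2$. It maps the address $a$ to the test $P(a\bmod r)$. Thus $|\cR|\le q^4$. For uniform $P$, each address receives a uniform test. By Lemma~\ref{lem:mod}, any set of at most $h^3$ addresses of one length receives three-wise independent tests for a suitable $r$.

\paragraph{Growing the load.} Fix a snapshot in the no case and put $\theta=\varphi/2$. For $w\in V^j$ define
\[
\omega(w)=\max\big\{0,\ \pi^{h-j}(\{w':ww'\in A\})-\theta(1-j/h)\big\}.
\]
We choose the rules one at a time. Given $R_1,\dots,R_j$, let $\ell_j$ be the sum of $\omega(w)$ over the words $w\in V^j$ whose addresses are accepted. Then $\ell_0=\theta$, and $\ell_h$ is the load.

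Suppose $\ell_j>0$, and let $m$ be the number of accepted words with $\omega(w)>0$. For each of them let $X_w=\sum_{v\in E[\chi_w]}\omega(wv)$, where $E$ is the test that $R_{j+1}$ assigns to the address of $w$. Then $\ell_{j+1}\ge\sum_wX_w$. For uniform $P$, \eqref{eq:test} gives
\[
\Pr[X_w=0]\ge\delta,\qquad \E X_w=\E_{v\sim\pi}\,\omega(wv)\ge\omega(w)+\theta/h.
\]
So we can always arrange $\ell_{j+1}\ge\ell_j+m\theta/h$. If $m>h^3$ at some step, this already gives $\ell_h\ge\theta h^2$. Otherwise Lemma~\ref{lem:dev} applies at every step, with $\sigma\ge\ell_j/\sqrt m$ by Cauchy--Schwarz. It gives a rule with
\[
\ell_{j+1}-\ell_j\ge\frac{m\theta}h+\frac{\delta\ell_j}{2\sqrt m}\ge\Big(\frac{m\theta}h\Big)^{1/3}\Big(\frac{\delta\ell_j}{2\sqrt m}\Big)^{2/3}=a\,\theta^{1/3}\ell_j^{2/3},\qquad a:=\Big(\frac{\delta^2}{4h}\Big)^{1/3}.
\]
Thus $y_j=(\ell_j/\theta)^{1/3}\ge1$ satisfies $y_{j+1}^3\ge y_j^3+ay_j^2\ge(y_j+a/7)^3$. Therefore $\ell_h\ge\theta(ha/7)^3=\theta\delta^2h^2/1372$. \qed

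\subsection{Proof of Theorem~\ref{thm:const}}

Throughout, $n$ is large in terms of $h$. We use a standard sampler. Given a set $\Omega$ and a prime $q\ge\max\{|\Omega|,D\}$, the \emph{seed} $(s,t)\in\F_q^2$ selects the $D$ elements numbered $((si+t)\bmod q)\bmod|\Omega|$ for $i\in[D]$. We always take $q=\operatorname{poly}(n)$.

\begin{lemma}\label{lem:samp}
If $G_1,\dots,G_m\subseteq\Omega$ each have density at least $p$ and $D\ge4m/p$, then for at least half of the seeds the sample meets every $G_i$.
\end{lemma}
\begin{proof}
The samples are pairwise independent, and each lies in $G_i$ with probability at least $p/2$. By Chebyshev's inequality, $G_i$ is missed with probability at most $2/(pD)\le1/(2m)$.
\end{proof}

A Label Cover instance is a bipartite graph on $U\cup W$ with an alphabet $\Sigma$ and a map $\tau_e:\Sigma\to\Sigma$ for each edge. A labeling satisfies $e=uw$ if $\tau_e$ maps the label of $u$ to that of $w$. Moshkovitz and Raz \cite{MR} give a constant $C_0$ with the following property. For $\varepsilon\ge1/\log n$, 3SAT reduces to Label Cover with $|\Sigma|\le\exp(\varepsilon^{-C_0})$, in time polynomial in $n$ and this bound. All edges can be satisfied in the yes case, and at most an $\varepsilon$ fraction in the no case. We take $\varepsilon=1/(256B^3)$.

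\paragraph{The tests.} Choose a prime $k\in[2B^4|\Sigma|^3,4B^4|\Sigma|^3]$ and regard $\Sigma$ as a subset of $\F_k$. Let $V=U\times\F_k$. Under $\pi$, the first coordinate is the left endpoint of a uniform edge, and the second is independent and uniform.

Labels $a,a'$ for $u,u'$ are \emph{consistent} if $\tau_e(a)=\tau_{e'}(a')$ for all edges $e=uw$ and $e'=u'w$, and also $a=a'$ when $u=u'$. Elements $(u,c,x)$ and $(u',c',x')$ of $V\times\F_k$ are \emph{compatible} if $x-ca=x'-c'a'$ for some consistent $a,a'$. Every test will consist of pairwise incompatible elements. Hence a satisfying labeling $(a_u)$ gives the solution $\chi(u,c)=ca_u$.

An entry of the list $\cE$ is specified by three things:
\begin{itemize}
\item an edge $u_0w$;
\item a seed selecting $D=64B^3$ edges at $w$, with left endpoints $u_1,\dots,u_D$ (one prime serves for all $w$);
\item a sequence of $B$ triples $(i,c,x)\in\{0,\dots,D\}\times\F_k^2$, with repetitions allowed.
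\end{itemize}
The entry is the set of the elements $(u_i,c,x)$ if its distinct members are pairwise incompatible, and is empty otherwise. Put $p_0=((D+1)k^2)^{-B}$.

\begin{lemma}\label{lem:gadget}
In the no case, for all $S\subseteq V$ and $\chi:V\to\F_k$, a uniform test $E$ has $\Pr[E[\chi]\cap S\ne\emptyset]\ge p_0\pi(S)$. If $\pi(S)\ge1/B$, then also $\Pr[|E[\chi]\cap S|\ge B]\ge p_0/(32B)$.
\end{lemma}
\begin{proof}
The first claim follows by considering singleton tests at $u_0$.

For the second, let $S_u=\{(c,\chi(u,c)):(u,c)\in S\}\subseteq\F_k^2$. The vertices $u$ with $|S_u|\ge k/(2B)$ have measure at least $1/(2B)$. Put $t=B^2|\Sigma|^2$. Call such a vertex \emph{labeled} if some line $x=ca_u+s_u$ with slope $a_u\in\Sigma$ contains at least $t$ points of $S_u$, and \emph{unlabeled} otherwise. One of the two kinds has measure at least $1/(4B)$.

If $u$ is unlabeled, each point of $S_u$ is compatible with fewer than $|\Sigma|t$ points of $S_u$. Since $|S_u|\ge B|\Sigma|t$, we can greedily pick $B$ pairwise incompatible points. So if the unlabeled vertices have measure at least $1/(4B)$, the probability in question is at least $p_0/(4B)$.

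Otherwise, let $w$ be the right endpoint of a uniform edge. Let $f_w$ be the fraction of edges at $w$ that come from labeled vertices. Group these edges $e=uw$ by the value $\tau_e(a_u)$, and let $m_w$ be the size of the largest group as a fraction of all edges at $w$. Then $\E f_w\ge1/(4B)$, and $\E m_w\le\varepsilon$ by soundness. So with probability at least $1/(8B)-16B^2\varepsilon=1/(16B)$, we have both $f_w\ge1/(8B)$ and $m_w\le1/(16B^2)$.

For such $w$, greedily merge groups into $B$ disjoint sets, each of density between $1/(16B^2)$ and $1/(8B^2)$. By Lemma~\ref{lem:samp}, half of the seeds meet all these sets. This gives $B$ sampled labeled vertices whose labels $a_1,\dots,a_B$ are pairwise inconsistent.

For the $i$th of these vertices, choose $(c_i,c_ia_i+s_i)$ uniformly and independently among its points on its line. Choices $i$ and $j$ are compatible only if
\[
c_i(a_i-a)-c_j(a_j-a')=s_j-s_i
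\]
for some consistent pair $(a,a')$, and such a pair differs from $(a_i,a_j)$. Together with $c_i=c_j$, this gives at most $|\Sigma|^2$ nontrivial linear equations. Each holds with probability at most $1/t$. Since $\binom B2|\Sigma|^2<t$, some choice consists of $B$ distinct, pairwise incompatible elements. The probability in question is therefore at least $p_0/(32B)$.
\end{proof}

\paragraph{The rules.} Put $m=B^{h-1}$, $p=p_0B^{-h-1}/32$ and $D'=\lceil4m/p\rceil$. A rule is given by a modulus $r\le bm^2+1$, a seed selecting $D'$ tests from $\cE$, and $m$ pairs (residue, index in $[D']$). It maps an address to the sampled test whose index is first paired with the residue of that address, or to $\emptyset$ if there is none. By Lemmas~\ref{lem:mod} and~\ref{lem:samp}, the rules have the following property.
\begin{quote}
$(*)$ Given at most $m$ addresses of one length, and for each a set of tests of density at least $p$, some rule maps every one of these addresses into its set.
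\end{quote}
For a large absolute constant $C$, we have $\log((bm^2+1)D')\le B^C$ and $mB^C\le\log n$. Thus $k$, $|\cE|$ and $|\cR|$ are polynomial in $n$.

\paragraph{Growing the load.} A random variable $Y\in[0,1]$ with finitely many values and mean $\psi>0$ has a threshold $t\in(0,1]$ with $t\Pr[Y\ge t]\ge\psi/(2\ln(2/\psi))$. Indeed, $\psi\le\psi/2+\int_{\psi/2}^1\Pr[Y\ge t]\,dt$.

Start from $A_h=A$. For $j=h,\dots,1$, apply this fact to $Y(w)=\pi(\{v:wv\in A_j\})$ with $w\sim\pi^{j-1}$. Call the threshold $\varphi_j$, and let $A_{j-1}=\{w:Y(w)\ge\varphi_j\}$. Put $\Gamma=2\ln(2B^{h+1})$, so that $\Gamma^h\le B$. By induction, each $\varphi_j$ and each $\pi^j(A_j)$ is at least $\varphi/\Gamma^h\ge B^{-h-1}$, and
\[
\varphi_j\,\pi^{j-1}(A_{j-1})\ge\pi^j(A_j)/\Gamma.
\]
In particular $A_0$ contains the empty word, and $\prod_j\varphi_j\ge\varphi/\Gamma^h$.

Let $n_j=B$ if $\varphi_j\ge1/B$, and $n_j=1$ otherwise; thus $n_j\ge B\varphi_j$. Suppose we have $n_1\cdots n_{j-1}\le m$ accepted words in $A_{j-1}$. By Lemma~\ref{lem:gadget}, for each of them at least a $p$ fraction of the tests accept $n_j$ extensions in $A_j$. By $(*)$, one rule achieves this for all of them. The final load is at least $\prod_jn_j\ge B^h\varphi/\Gamma^h$. \qed

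\section{A Nearly Matching Algorithm}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. We assume that $N$ exceeds a suitable constant, and set $Q=2^{16}$ and $\Lambda=10\ln N$. All hidden constants in this section are absolute.

\subsection{Pseudo-Schedules}

A \emph{pseudo-schedule} of degree $D$ and horizon $T$ is a consistent family of distributions of completion times $(X_x)_{x\in S}\in[T]^S$, one for each set $S$ of at most $D$ jobs. It must satisfy two conditions:
\begin{itemize}
\item $\Pr[X_y\le X_x]=0$ whenever $x\prec y$;
\item $\sum_{x\in M}\Pr[\mathcal A,\,X_x=t]\le\Pr[\mathcal A]$ for every machine $M$, every time $t$, and every assignment $\mathcal A$ of times to fewer than $D$ jobs.
\end{itemize}
This is a Sherali--Adams relaxation \cite{SA}, a linear program of size $(NT)^{O(D)}$. We find the least $T$ for which there is a pseudo-schedule of degree $2h+4$, where $h=\lceil\log_QT\rceil$. Then $T\le\OPT\le N$, and every machine has at most $T$ jobs.

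A pseudo-schedule $\mu$ of degree at least $4$ has a \emph{mean} $c(x)=\E X_x$. Writing $\bar X_x=X_x-c(x)$, it also has a pseudometric
\[
d(x,y)=\tfrac14\,\E|\bar X_x-\bar X_y|.
\]

\begin{lemma}[Local density]\label{lem:dens}
Fix a job $y$, a machine $M$, and an interval $I$ of length $r\ge1$. At most $36r$ jobs $x\in M$ have $d(x,y)\le r$ and $c(x)\in I$.
\end{lemma}
\begin{proof}
Each such $x$ has $|\bar X_x-\bar X_y|\le8r$ with probability at least $1/2$. In that event, $X_x$ lies in an interval of length $17r$ determined by $X_y$. Given $X_y$, the expected number of jobs of $M$ in this interval is at most $17r+1\le18r$.
\end{proof}

\begin{lemma}[Reweighting]\label{lem:tilt}
For jobs $y,z$ there are a function $D_{yz}:J\to\mathbb R$ and pseudo-schedules $\mu^\pm_{yz}$, of degree two less than $\mu$, with means $c\pm D_{yz}$ and metrics between $d/4$ and $4d$. Moreover, $D_{yz}$ is $1$-Lipschitz for $d$, and $D_{yz}(z)-D_{yz}(y)=d(y,z)$.
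\end{lemma}
\begin{proof}
Let $\sigma=\operatorname{sign}(\bar X_z-\bar X_y)$ and $D_{yz}(x)=\frac14\E[\sigma\bar X_x]$. The claims about $D_{yz}$ are immediate. Reweight $\mu$ by $1\pm(\sigma-\E\sigma)/4\in[1/2,3/2]$. This preserves the constraints and gives the stated means. Finally, $\E|Y-\E Y|$ lies between $\min_a\E|Y-a|$ and twice that value, and reweighting changes this minimum by a factor in $[1/2,3/2]$.
\end{proof}

\subsection{Random Cells}

Fix $\mu$ and a scale $\theta$, and put $\theta'=\theta/Q$. Define
\[
Z_x(t)=\sum_{z\in J}e^{-d(x,z)/t}\in[1,N],\qquad g(x)=\ln\frac{Z_x(4\theta)}{Z_x(\theta/2)}.
\]
A \emph{cell} consists of a uniform \emph{center} $y\in J$ and independent exponential variables $s$ and $(E_z)_{z\in J}$ of mean $1$. It defines
\[
\ell_z(x)=D_{yz}(x)-D_{yz}(y)-\tfrac12d(y,z),\qquad u_z(x)=\ell_z(x)+\theta\ln(s/E_z),\qquad u=\max_zu_z.
\]
The cell \emph{touches} $x$ if $u(x)\le\theta'$, and \emph{covers} $x$ if $u(x)<-\theta'$.

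Draw $N^3$ independent cells, indexed by $i$. Repeat the whole draw until every job is covered and no cell touches a job at distance more than $\Lambda\theta$ from its center. Cell $i$ is \emph{active} for $x$ if it touches $x$ and no earlier cell covers $x$. Let $\nu(x)$ count the pairs $(i,z)$ with $i$ active and $|u_{i,z}(x)|\le\theta'$.

\begin{lemma}\label{lem:cells}
Each attempt succeeds with probability at least $1/2$. For every $x$,
\[
\E e^{9\nu(x)}\le4,\qquad\E\max_{i\text{ active}}d(x,y_i)\le(13+8g(x))\,\theta.
\]
\end{lemma}
\begin{proof}
Consider one cell with a given center $y$. Put $w_z=e^{\ell_z(x)/\theta}$ and $S=\sum_zw_z$. Lemma~\ref{lem:tilt} and the triangle inequality give
\[
\tfrac12d(x,y)-\tfrac32d(x,z)\le\ell_z(x)\le\tfrac32d(x,y)-\tfrac12d(x,z).
\]
Consequently,
\[
1\le e^{d(x,y)/(2\theta)}Z_x(2\theta/3)\le S\le e^{3d(x,y)/(2\theta)}Z_x(2\theta).
\]
Also $\Pr[u(x)\le t\theta\mid y]=\E\exp(-sSe^{-t})=1/(1+Se^{-t})$. So given $y$, the cell touches $x$ with probability at most $3/S$ and covers it with probability at least $1/(4S)$. Averaging over $y$, the covering probability $p$ satisfies
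\begin{equation}\label{eq:cover}
p\ge\frac{Z_x(2\theta/3)}{4NZ_x(2\theta)}\ge\frac1{4N^2},\qquad
\E\big[e^{d(x,y)/(4\theta)};\text{ touches}\big]\le\frac{3Z_x(4\theta)}{NZ_x(2\theta/3)}\le12e^{2g(x)}p.
\end{equation}
An attempt therefore fails with probability at most $Ne^{-N/4}+3N^4e^{-\Lambda/2}\le1/2$. It now suffices to work with an infinite unconditioned sequence of cells, at the cost of a factor $2$ in expectations of nonnegative variables.

By \eqref{eq:cover}, the expected sum of $e^{d(x,y_i)/(4\theta)}$ over the active cells is at most $12e^{2g(x)}$, and at most $24e^{2g(x)}$ after conditioning. Jensen's inequality gives the bound on the distance.

For the bound on $\nu$, put $a=e^9$ and $\epsilon=1/Q$, so that $a\epsilon\le1/6$. In a single cell, let $\nu_1$ count the $z$ with $|u_z(x)|\le\theta'$. Write $t_z^\pm=sw_ze^{\pm\epsilon}$. Using $1+a(e^t-1)\le e^{at}$ for $t\ge0$,
\begin{align*}
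\E[a^{\nu_1};\text{ touches}\mid y,s]
&=\prod_z\big(e^{-t_z^+}+a(e^{-t_z^-}-e^{-t_z^+})\big)\\
&\le\prod_ze^{-t_z^++a(t_z^+-t_z^-)}\le\exp\big(-sSe^\epsilon(1-2a\epsilon)\big).
\end{align*}
Averaging over $s$ and $y$ bounds this by $p/(1-2a\epsilon)\le3p/2$. Covering cells have $\nu_1=0$ and contribute $p$. So cells that touch $x$ without covering it contribute at most $p/2$. Hence $\E a^{\nu(x)}\le\sum_{i\ge0}(1-p+p/2)^ip=2$ before conditioning.
\end{proof}

\subsection{Rounding}

We build a random tree with levels $0,\dots,h$, and put $\theta_j=Q^{h-j}$. Each node $\beta$ has a pseudo-schedule $\mu_\beta$ and a \emph{base function} $b_\beta$, equal to the mean of $\mu_\beta$ plus a constant. The root has the solution of the linear program, with its mean as base.

A node $\beta$ at level $j$ draws a uniform shift $\xi_\beta\in[0,\theta_j/2]$ and sets $\hat b_\beta=b_\beta+\xi_\beta$. If $j=h$, it outputs $f_\beta=\hat b_\beta$. Otherwise it independently draws cells for $\mu_\beta$ at scale $\theta_j$, and each cell $i$ gives it the following children:
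\begin{itemize}
\item $P_i$, with pseudo-schedule $\mu_\beta$ and base $\hat b_\beta$;
\item $H^\pm_{i,z}$ for each $z\in J$, with pseudo-schedule $(\mu_\beta)^\pm_{y_iz}$ and base $\hat b_\beta\pm u_{i,z}$.
\end{itemize}
These bases have the required form, because $u_{i,z}-D_{y_iz}$ is constant. Identifying each child with its output, the node returns $f_\beta=F_1$, where $F_{N^3+1}=-\infty$ and, pointwise,
\[
F_i=\max\Big\{\min\big(F_{i+1},\ \max_zH^+_{i,z}\big),\ \min\big(P_i,\ \min_zH^-_{i,z}\big)\Big\}.
\]
The tree has $N^{O(h)}$ nodes. We call the shift and cells of a node its \emph{draw}. The \emph{candidates} of $\beta$ for a job $x$ are the $P_i$ with $i$ active, and the $H^\pm_{i,z}$ with $(i,z)$ counted by $\nu(x)$.

\begin{lemma}\label{lem:formula}
Let $\beta$ be a node at level $j$.
\begin{enumerate}
\item[(a)] $f_\beta(y)\ge f_\beta(x)+1$ whenever $x\prec y$.
\item[(b)] $b_\beta\le f_\beta\le b_\beta+\theta_j$.
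\item[(c)] If $j<h$, there are at most $1+3\nu(x)$ candidates for $x$, and their bases at $x$ are within $\theta_{j+1}$ of $\hat b_\beta(x)$. The value $f_\beta(x)$ is a min--max expression in their outputs at $x$, and this expression is determined by the draw of $\beta$.
\end{enumerate}
Parts (b) and (c) remain true if the children's outputs are replaced by arbitrary values obeying (b).
\end{lemma}
\begin{proof}
Part (a) holds for means, and is preserved by adding constants and by taking minima and maxima.

For the rest, use induction from the leaves. Evaluate everything at $x$, normalize $\hat b_\beta(x)=0$, and write $\theta'=\theta_{j+1}$. Then
\[
P_i\in[0,\theta'],\qquad\max_zH^+_{i,z}\in[u_i,u_i+\theta'],\qquad\min_zH^-_{i,z}\in[-u_i,-u_i+\theta'].
\]
If cell $i$ covers $x$, then $F_i=P_i\in[0,\theta']$. Go backwards from the first covering cell, assuming $F_{i+1}\in[0,\theta']$. If cell $i$ does not touch $x$, then $F_i=F_{i+1}$.

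In the remaining case $|u_i|\le\theta'$. Both terms of the outer maximum are at most $\theta'$, and one is nonnegative, according to the sign of $u_i$. So $F_i\in[0,\theta']$. An index $z$ with $u_{i,z}<-\theta'$ has $H^+_{i,z}<0$ and $H^-_{i,z}>\theta'$, and can be deleted without changing $F_i$.

This proves (b), since $\theta_j/2+\theta'\le\theta_j$. It also proves (c), since every active cell except the last contributes at least one pair to $\nu(x)$.
\end{proof}

\subsection{Live Nodes}\label{sec:live}

Fix a job $x$ and a node $\beta$ at level $j$, and condition on the draws of its proper ancestors. We work inside the subtree of $\beta$. For $j\le i\le h$, let $\cF_i$ be generated by the draws at levels less than $i$. Let $v_i$ be the value that $f_\beta(x)$ would take if every node at level $i$ output its base. By Lemma~\ref{lem:formula}(b),
\[
v_i\le f_\beta(x)\le v_i+\theta_i.
\]
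The \emph{live} sets are defined by $\cL_j=\{\beta\}$ and
\[
\cL_{i+1}=\{\gamma:\ \gamma\text{ is a candidate of a node of }\cL_i,\ \ |b_\gamma(x)-v_{i+1}|\le\theta_{i+1}\}.
\]
The output of any other candidate lies strictly outside $[v_{i+1},v_{i+1}+\theta_{i+1}]$, on a side known from its base. It can therefore be replaced by $\pm\infty$. By induction, given $\cF_i$, the value $f_\beta(x)$ is a min--max expression in the outputs of $\cL_i$. In particular, it equals one of these outputs.

Suppose a node $\gamma$ at level $i$ comes from a cell with center $y$, and let $d$ be its parent's metric. Define
\[
r_\gamma(x)=1+\min\{\Lambda,\ d(x,y)/\theta_{i-1}\}.
\]
The root has $r_\gamma(x)=1$. Put $m_i=|\cL_i|$ and $\rho_i=\max_{\gamma\in\cL_i}r_\gamma(x)$.

\begin{lemma}\label{lem:live}
We have $\E e^{3m_i}=O(1)$ for every $i$, and $\E\sum_{i=j}^h\rho_i=O(\Lambda\log^2\Lambda)$.
\end{lemma}
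\begin{proof}
Let $n_\gamma$ be the number of candidates of $\gamma$. By Lemmas~\ref{lem:cells} and~\ref{lem:formula}, whatever the history, $\E e^{3n_\gamma}\le C_1:=4e^3$. Hence also $\E n_\gamma\le2$.

\emph{The number of live nodes.} The value $v_{i+1}$ is the base of a candidate of some $\gamma^*\in\cL_i$. So any $\gamma\in\cL_i$ with a live child has $|\hat b_\gamma(x)-\hat b_{\gamma^*}(x)|\le3\theta_{i+1}$. Fix a choice of $\gamma^*$ and its shift. For the other nodes $\gamma$, these events are independent of each other and of the cells, and each has probability at most $12/Q$. Summing over the choice of $\gamma^*$,
\[
\E[e^{3m_{i+1}}\mid\cF_i]\le m_iC_1(1+12C_1/Q)^{m_i}\le C_1e^{m_i}.
\]
Jensen's inequality and induction give $\E e^{3m_i}\le C_1^{3/2}$.

\emph{Live nodes have recent common ancestors.} Put $s=\lceil2\log_2\Lambda\rceil$. Call the outcome \emph{bad} if, for some $i$, two nodes of $\cL_{i+s}$ have different ancestors at level $i$. Given $\cF_i$, fix distinct $\gamma,\gamma'\in\cL_i$. The expected number of pairs reached from them by $s$ successive steps to candidates is at most $4^s$. This set of pairs does not depend on $\xi_\gamma$.

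Both members of a pair can be live only if their bases differ by at most $2\theta_{i+s}$. Over the choice of $\xi_\gamma$, this has probability at most $8Q^{-s}$. Therefore
\[
\Pr[\text{bad}]\le\sum_i8(4/Q)^s\,\E m_i^2=O(1/\Lambda).
\]

\emph{Telescoping.} Write $Z^\gamma$ for the function $Z_x$ in the metric of $\gamma$, and let
\[
G_i=\max_{\gamma\in\cL_i}\ln\frac{Z^\gamma(4\theta_i)}{Z^\gamma(\theta_i/2)}\le\ln N.
\]
Suppose the outcome is not bad, and let $\omega_j,\dots,\omega_h$ be the path to a live leaf. Put $\zeta_i=\ln Z^{\omega_i}(4\theta_i)$, extended by $\zeta_i=\ln N$ for $i<j$ and $\zeta_i=0$ for $i>h$.

A node $\gamma\in\cL_i$ is $s$ tree edges from $\omega_{i-s}$ and at most $3s$ edges from $\omega_{i+s}$, whenever these nodes exist. Each edge changes the metric by a factor of at most $4$, and $Q^s\ge8\cdot4^{3s}$. Hence
\[
\ln Z^\gamma(4\theta_i)\le\zeta_{i-s},\qquad\ln Z^\gamma(\theta_i/2)\ge\zeta_{i+s}.
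\]
It follows that $\sum_iG_i\le\sum_i(\zeta_{i-s}-\zeta_{i+s})\le2s\ln N$. Including the bad outcomes, $\E\sum_iG_i=O(\Lambda\log\Lambda)$.

Finally, Lemma~\ref{lem:cells} gives $\E[\rho_{i+1}\mid\cF_i]\le m_i(14+8G_i)$. Also
\[
m_iG_i\le G_i\ln\Lambda+\Lambda m_i\one[m_i>\ln\Lambda],
\]
and the last term has expectation $O(1)$ by the first part. Sum over $i$, using $h\le\Lambda$ and $\rho_j\le\Lambda+1$.
\end{proof}

\subsection{Machine Loads}

Fix an interval $I$ of length $1$. Put
\[
\kappa=72Q(1+\lceil\log_2\Lambda\rceil),\qquad\lambda=\frac{c_0}{\Lambda\ln^5\Lambda},
\]
where $c_0>0$ is a small absolute constant. For a job $x$ and a node $\gamma$ at level $i$, define an exponent and an operator by
\[
q_\gamma(x)=\kappa\,\theta_i\,r_\gamma(x),\qquad
\mathcal T_\gamma^xY=\frac1{q_\gamma(x)}\ln\E_\gamma\,e^{q_\gamma(x)Y}.
\]
Here $\E_\gamma$ averages over the draw of $\gamma$, given the draws of its ancestors. The operator is monotone in $Y$ and in the exponent. Summands that do not depend on the draw of $\gamma$ pass through it unchanged.

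Order the nodes level by level. Let $\Phi_\beta(x)$ be the result of applying the operators of the subtree of $\beta$, from last to first, to $\lambda\one[f_\beta(x)\in I]$.

\begin{lemma}\label{lem:single}
Every node $\beta$ at level $j$ has $\Phi_\beta(x)\le4\lambda/\theta_j$, whatever the draws of its ancestors.
\end{lemma}
\begin{proof}
We use downward induction on $j$ and the notation of Section~\ref{sec:live}. By convention, $\theta_{h+1}=m_{h+1}=1$ and $v_{h+1}=f_\beta(x)$. Let $\phi_i$ be the result of applying only the operators at levels at least $i$. Thus $\phi_j=\Phi_\beta(x)$ and $\phi_{h+1}=\lambda\one[f_\beta(x)\in I]$.

Let $\mathcal N_i$ be the event that $[v_i,v_i+\theta_i]$ meets $I$. We claim that for $j\le i\le h$,
\begin{equation}\label{eq:apriori}
\phi_{i+1}\le\frac{4\lambda m_{i+1}}{\theta_{i+1}}\,\one[\mathcal N_{i+1}].
\end{equation}
This is clear for $i=h$, and also when $\mathcal N_{i+1}$ fails. Otherwise use
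\[
\one[f_\beta(x)\in I]\le\sum_{\gamma\in\cL_{i+1}}\one[f_\gamma(x)\in I].
\]
The summands depend on disjoint subtrees, so the operators act on them separately. This gives $\phi_{i+1}\le\sum_{\gamma\in\cL_{i+1}}\Phi_\gamma(x)$, and the induction hypothesis yields \eqref{eq:apriori}.

Given $\cF_i$, only the draws of live nodes at level $i$ affect $\phi_{i+1}$. Raise all their exponents to $q_i=\kappa\theta_i\rho_i$. Since $e^t\le1+t+t^2e^t$ for $t\ge0$,
\[
\phi_i\le\frac1{q_i}\ln\E[e^{q_i\phi_{i+1}}\mid\cF_i]\le\E\big[\phi_{i+1}+q_i\phi_{i+1}^2e^{q_i\phi_{i+1}}\mid\cF_i\big].
\]
For small $c_0$, \eqref{eq:apriori} implies $q_i\phi_{i+1}\le m_{i+1}/\ln\Lambda$. Iterating the last display, we get
\[
\Phi_\beta(x)\le\lambda\Pr[f_\beta(x)\in I]+16Q\kappa\lambda^2\sum_{i=j}^h\E\Big[\rho_i\,m_{i+1}^2\,e^{m_{i+1}/\ln\Lambda}\,\frac{\one[\mathcal N_{i+1}]}{\theta_{i+1}}\Big].
\]
The shift $\xi_\beta$ translates all values in the subtree equally, and does not affect $\rho_i$ or $m_{i+1}$. Given all other randomness, $f_\beta(x)\in I$ has probability at most $2/\theta_j$, and $\mathcal N_{i+1}$ has probability at most $4\theta_{i+1}/\theta_j$. Splitting according to whether $m_{i+1}\le\ln\Lambda$ gives
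\[
\rho_i\,m_{i+1}^2\,e^{m_{i+1}/\ln\Lambda}\le e\,\rho_i\ln^2\Lambda+2e^{3m_{i+1}}.
\]
By Lemma~\ref{lem:live},
\[
\Phi_\beta(x)\le\frac{2\lambda}{\theta_j}\big(1+O(\kappa\lambda\Lambda\log^4\Lambda)\big)=\frac{2\lambda}{\theta_j}\big(1+O(c_0)\big).
\]
This is at most $4\lambda/\theta_j$ for small $c_0$.
\end{proof}

Let $f$ be the output of the root.

\begin{lemma}\label{lem:load}
Every machine $M$ satisfies $\E\exp\big(\lambda\,|\{x\in M:f(x)\in I\}|\big)\le e$.
\end{lemma}
\begin{proof}
Start with $Y_x=\lambda\one[f(x)\in I]$ for $x\in M$, and process the nodes from last to first. At node $\gamma$, let $M_\gamma$ be the set of $x$ for which the current $Y_x$ depends on the draw of $\gamma$. We show below that
\begin{equation}\label{eq:holder}
\sum_{x\in M_\gamma}\frac1{q_\gamma(x)}\le1.
\end{equation}
H\"older's inequality then gives $\E_\gamma\exp(\sum_xY_x)\le\exp(\sum_x\mathcal T^x_\gamma Y_x)$, and we replace each $Y_x$ by $\mathcal T_\gamma^xY_x$. At the end, Lemma~\ref{lem:single} bounds the expectation by $\exp(4\lambda|M|/\theta_0)\le e$, because $|M|\le T\le\theta_0$.

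For the root, \eqref{eq:holder} follows from $|M|\le\theta_0$. Now let $\gamma$ be at level $i\ge1$. Let $y$ be the center of its cell, and let $c,d$ be the mean and metric of its parent.

If $x\in M_\gamma$, then $\gamma$ is live for $x$ in the whole tree and $\mathcal N_i$ holds. So $b_\gamma(x)$ is within $2\theta_i$ of $I$. By Lemma~\ref{lem:formula}(c), $c(x)$ lies in an interval, independent of $x$, of length $6\theta_i+1\le\theta_{i-1}$. Also $d(x,y)\le\Lambda\theta_{i-1}$, since the cell touches $x$.

By Lemma~\ref{lem:dens}, at most $36\cdot2^t\theta_{i-1}$ jobs of $M_\gamma$ lie within distance $2^t\theta_{i-1}$ of $y$, for each $t\ge0$. Summing over dyadic ranges of the distance,
\[
\sum_{x\in M_\gamma}\frac1{q_\gamma(x)}=\frac Q\kappa\sum_{x\in M_\gamma}\frac1{\theta_{i-1}+d(x,y)}\le\frac Q\kappa\cdot72(1+\lceil\log_2\Lambda\rceil)=1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

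By Lemma~\ref{lem:formula}(b), $f$ takes values in $[1,(Q+1)T]$. Group the jobs by $\lfloor f\rfloor$. There are $O(T)$ groups, and by Lemma~\ref{lem:formula}(a) all predecessors of a job lie in earlier groups.

Apply Lemma~\ref{lem:load} and Markov's inequality to each of the $O(N^2)$ pairs of a machine and a group. With probability $1-O(N^{-2})$, no machine has more than $4\lambda^{-1}\ln N$ jobs in any group. We check this condition and repeat the rounding if it fails. Running the groups one after another gives makespan
\[
O(T\lambda^{-1}\log N)=O\big(\log^2N\,(\log\log N)^5\big)\cdot\OPT.
\]
The linear program and the tree both have size $N^{O(\log N)}$.

Real-valued randomness is only a convenience. The variables can be sampled bit by bit as needed. Moreover, perturbing the additive constant of each leaf by at most $1$ preserves Lemma~\ref{lem:formula}(a) and at most triples the bound on the load of a group. \qed

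\end{document}
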